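# Absolute local constants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $L$-functions over function fields of odd characteristic. To every local symplectic Galois representation over a finite field, however wildly ramified, we attach a canonical trivialization of a characteristic class of degree three. No additive character has to be chosen. We prove that these trivializations determine the central value of every global symplectic $L$-function modulo squares, and that they refine the local $\varepsilon$-factors. This solves a problem of Abdurrahman and Venkatesh, whose formula concerns unramified representations.

## §1. Symplectic $L$-functions modulo squares

This section fixes the notation, recalls what is known, and states the main theorem. The proof occupies §§2–4.

**1.1. The spinor norm.** Let $\Lambda$ be a finite field of odd characteristic $\ell$ with more than 9 elements. (A smaller field may be replaced by its cubic extension, which has the same square classes.) Let $\eta$ be the nontrivial element of $\Lambda^\times/\Lambda^{\times2}$. We regard this group as the second factor of
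$$A=\{\pm1\}\times\Lambda^\times/\Lambda^{\times2}.$$

For an isometry $\varphi$ of a nondegenerate quadratic space $H$ over $\Lambda$, put $\nu(\varphi)=(\det\varphi,\theta(\varphi))\in A$. Here $\theta$ is the spinor norm, which sends the reflection in a vector $a$ to the class of $(a,a)$. The homomorphism $\nu$ is multiplicative under orthogonal sums and trivial on unipotent elements. If $\varphi$ preserves a totally isotropic subspace $N$, then
$$\nu(\varphi)=\nu(\varphi|N^\perp/N)\cdot\det(\varphi|N).\tag{1-1}$$
We set $\Delta(H,\varphi)=2^{\dim H}\,\nu(-\varphi)$. By Zassenhaus [Z], $\Delta(H,\varphi)=\det(1-\varphi)$ whenever this determinant is nonzero.

**1.2. The central value.** A *curve* is smooth and projective, but need not be connected. A *symplectic sheaf* is a locally constant sheaf of $\Lambda$-spaces of rank $2r$ with a perfect alternating pairing into $\Lambda(1)$.

Let $X$ be a curve over a field $k$ with $q$ elements, of characteristic $p\neq2,\ell$. Let $V$ be a symplectic sheaf on a dense open subset $j:U\to X$, and put $H^i=H^i(\bar X,j_*V)$. The space $H^1$ is the image of $H^1_c(\bar U,V)$ in $H^1(\bar U,V)$. It carries a nondegenerate symmetric form, preserved by the geometric Frobenius $F$, and $H^2$ is dual to $H^0$. Define
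$$\Delta(X,V)=\Delta(H^1,F)\cdot\det(-F|H^0)\in A.\tag{1-2}$$

The first component of (1-2) is the sign in the functional equation of
$$L(V,T)=\prod_i\det(1-TF|H^i)^{(-1)^{i+1}}.$$
The centre of this equation is $T=1$. If $1$ is not an eigenvalue of $F$ on $H^*$, the second component of (1-2) is the square class of $L(V,1)$.

**1.3. The class $e$.** Put $G=\mathrm{Sp}_{2r}(\Lambda)$ and $\tilde G=\mathrm{GSp}_{2r}(\Lambda)$. The integral groups $H_1$ and $H_2$ vanish for $G$ and for $\mathrm{SL}_r(\Lambda)$ [St], and $H^3(G;\mathbf Z/2)=\mathbf Z/2$ [FP]. By the Hochschild–Serre spectral sequence, the generator extends uniquely to a class $e\in H^3(\tilde G;\mathbf Z/2)$ which vanishes on the subgroup of matrices $\mathrm{diag}(1,\dots,1,\mu,\dots,\mu)$.

A symplectic sheaf $V$ on a scheme $Y$ thus has a class $e(V)\in H^3(Y,\mathbf Z/2)$. This class vanishes for $V^0=\Lambda^r\oplus\Lambda(1)^r$.

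**1.4. Trivializations.** We use the formalism of Kim [K] in the following form. Fix a complex $J$ of finite $\mathbf F_2[\tilde G]$-modules whose only cohomology is $\mathbf Z/2$ in degrees $-2$ and $0$, and whose extension class is $e$. The sheaf $V$ twists $J$ into a complex $J_V$ on $Y$. A *trivialization* of $e(V)$ is a class in $H^0(Y,J_V)$ with image $1$ in $H^0(Y,\mathbf Z/2)$. If $e(V)=0$, the trivializations form a torsor under $H^2(Y,\mathbf Z/2)$.

A *local datum* is a pair $x=(K,V)$, where $K$ is a local field of characteristic $p$ and $V$ is a symplectic sheaf on $\mathrm{Spec}\,K$. It has exactly two trivializations. If $V$ is unramified, exactly one of them extends over the ring of integers; we call it $t^0$.

Let $V$ be a symplectic sheaf on $U=X-S$, with $S$ finite. Trivializations $t=(t_v)_{v\in S}$ of the local data $V_v$ lift $e(V)$ to a relative class in $H^3_c(U,\mathbf Z/2)$. Its trace is the *Chern–Simons invariant*
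$$\mathrm{CS}(V,t)\in\mathbf Z/2.$$
It changes when one $t_v$ is changed. It is unaffected by adding to $S$ an unramified place with the trivialization $t^0$. For empty $S$ it is the trace of $e(V)$.

**1.5. Earlier work.** The sign of the functional equation is a product of local constants, by the theorem of Langlands and Deligne [D1].

Abdurrahman and Venkatesh [AV] discovered a cohomological formula for the square class of the central value. In our notation it says that, for *unramified* $V$, the number $L(V,1)$ is a square exactly when $e(V)$ has trace zero. They proved it assuming that the geometric monodromy is $G$, that $|\Lambda|\equiv\pm1\pmod 8$, and that $q$ is congruent to $1$ modulo $8$, is a square in $\mathbf F_\ell$, and is prime to $|G|$.

In the subsection "Generalizations" of their introduction they pose the ramified problem: is the defect in this formula a product of local invariants, and do these invariants refine the local $\varepsilon$-factors? The following theorem answers the first question, and Theorem 5.3 answers the second.

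**1.6. Theorem.** *Let $p\ne2,\ell$. There is a unique way to assign to every local datum $x$ a sign $w(x)$ and a trivialization $t(x)$ with the following properties.*

*(A) The assignment is compatible with isomorphisms of local data, and gives $(1,t^0)$ on unramified data.*

*(B) For every curve $X$ over $\mathbf F_p$ and every symplectic sheaf $V$ on a dense open subset of $X$,*
$$\Delta(X,V)=\Big(\prod_v w(V_v),\ \ p^{\,r\chi(\mathcal O_X)}\,\eta^{\,\mathrm{CS}(V,(t(V_v)))}\Big).\tag{1-3}$$

In particular, let $X$ be geometrically connected of genus $g$ over $\mathbf F_q$, and suppose that $1$ is not an eigenvalue of Frobenius. Then
$$L(V,1)\equiv q^{r(g-1)}\,\eta^{\,\mathrm{CS}(V,(t(V_v)))}\pmod{\Lambda^{\times2}}.$$
Nothing is assumed about the ramification or the monodromy of $V$.

Farber and Turaev [FT] use duality to make the torsion of a closed manifold an absolute invariant. We do something similar in §2. In §§3–4 we close up a ramified curve, in characteristic zero, by a cap which depends only on the local data.

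## §2. The square class of the torsion

We need a formula for the spinor norm of a surface automorphism. It is due to Abdurrahman and Venkatesh [AV, Theorem 2.1], who work over any field of characteristic other than 2; we give a short proof over $\Lambda$. It rests on two points of [FT]: the torsion of a bundle of even rank is a well defined element of a determinant line, and duality pairs such elements.

In this section manifolds are connected and oriented, $V$ is a flat bundle with structure group $G$, and $V_*$ is its fibre. Every space whose determinant is taken has even dimension, so no signs arise from reordering bases.

**2.1. Based Lagrangians.** Let $H$ be a split quadratic space of dimension $2n$, with $n$ even. A *based Lagrangian* is a Lagrangian subspace $L$ with a nonzero element of $\det L$. The group $O(H)$ acts transitively on based Lagrangians, and $\nu$ is trivial on the stabilizers by (1-1). So we may define
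$$[L':L]=\nu(\varphi),\qquad\text{where }\varphi(L)=L'.$$
This symbol is multiplicative under orthogonal sums. If $N\subset L\cap L'$, it can be computed in $N^\perp/N$.

If $L\cap L'=0$, then $[L':L]$ is the determinant of the pairing $L\times L'\to\Lambda$ in the given volume elements. Indeed, dual bases $a_i,b_i$ are interchanged by the product of the reflections in the $n$ vectors $a_i-b_i$. These have equal norms and $n$ is even, so $\nu$ is trivial on the product. It remains to rescale one basis and use (1-1).

**2.2. Definition of the invariant.** Let $W$ be a handlebody of genus $g$ with $H^0(W;V)=0$. A free basis of $\pi_1W$ identifies the space of crossed homomorphisms with $V_*^g$, so that $H^1(W;V)=V_*^g/V_*$. The symplectic volume of $V_*$ gives a volume element of this quotient, the torsion of $W$. Nielsen moves have determinant $1$, so it does not depend on the basis.

Let $M=W_1\cup_\Sigma W_2$ be a Heegaard splitting of a closed 3-manifold with $H^0(M;V)=0$. The quadratic space $H=H^1(\Sigma;V)$ has dimension $4r(g-1)$, and $L_i=H^1(W_i;V)$ is a based Lagrangian in it. Set
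$$\mathcal T(M,V)=[L_2:L_1]\in A.$$

**2.3. Lemma.** *(A) $\mathcal T(M,V)$ does not depend on the splitting.*

*(B) It is multiplicative under connected sums of manifolds and direct sums of bundles.*

*(C) It is unchanged by integral surgery along a knot with trivial holonomy.*

*(D) If $V$ is acyclic, it is the square class of the Reidemeister torsion.*

*Proof.* (A) By the Reidemeister–Singer theorem it suffices to consider a stabilization. This adds to $H$ the orthogonal summand $H^1(T^2)\otimes V_*$. It adds to $L_1$ and $L_2$ two transversal copies of $V_*$, whose pairing has determinant $1$.

(B) The case of direct sums is clear. On $\Sigma\#\Sigma'$, the classes supported on the neck form an isotropic subspace $N\cong V_*$ contained in both Lagrangians. We have $N^\perp/N=H\perp H'$, and the Lagrangians reduce to $L_i\oplus L_i'$ with their volume elements.

(C) Place the knot on a Heegaard surface so that the surgery changes the gluing by a Dehn twist. Since $V$ is trivial near the knot, the twist acts on $H$ by a map $u$ with $(u-1)^2=0$. Hence $\nu(u)=1$.

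(D) Let $C^*$ be the cochain complex of the splitting. Then $C^1/C^0=L_1$, and duality identifies $\ker(C^2\to C^3)$ with $L_2^\vee$, preserving volumes. The differential between these spaces is, up to sign, the pairing of $L_1$ with $L_2$. Now apply 2.1. ∎

**2.4. Theorem.** $\mathcal T(M,V)=\eta^{\langle e(V),[M]\rangle}$.

*Proof.* The double of a handlebody with holonomy group $G$ has $\mathcal T=1$. By taking a connected sum with it, we may restrict to bundles with holonomy group $G$.

Consider a connected bordism over $BG$ between two such manifolds, without 0- and 4-handles. Since the holonomy is onto, we can slide the feet of the 1-handles until these handles have trivial holonomy. Their effect on the boundary is then that of 0-surgery on a trivial link. The same applies to the 3-handles, viewed from the other end. The 2-handles are attached along knots with trivial holonomy. By 2.3(B),(C), we obtain a homomorphism
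$$\mathcal T:H_3(G)=\Omega_3(BG)\to A.$$

These homomorphisms are compatible with the inclusions $\mathrm{Sp}_{2r}\subset\mathrm{Sp}_{2r+2}$. To see this, take a further connected sum, add a null-bordant bundle of rank two with full holonomy, and use 2.3(B). Each component of $\mathcal T$ is either trivial or given by $e$. So it suffices to find, for $r=1$, a manifold with $\mathcal T=\eta$.

Put $s=|\Lambda|$. A Sylow 2-subgroup $Q$ of $\mathrm{SL}_2(\Lambda)$ is generalized quaternion of order $4m$, where $2m$ is the 2-part of whichever of $s\pm1$ is divisible by 4. The manifold $S^3/Q$ has a Seifert fibration over $S^2(2,2,m)$. The regular fibre has holonomy $-1$, and the singular fibres have holonomies of orders $4,4,2m$.

Cut out the three singular fibres. All the pieces are acyclic. The complement has torsion $4^{\pm1}$ and the tori have torsion $1$. Up to inversion, the solid tori contribute $2$, $2$ and $2-\zeta-\zeta^{-1}$, where $\zeta$ has order $2m$. Write $-\zeta=\xi^2$, so that $2-\zeta-\zeta^{-1}=(\xi+\xi^{-1})^2$. Since $\xi$ has order $4m$, we have $\xi^s=-\xi^{\pm1}$, and so $\xi+\xi^{-1}\notin\Lambda$. By 2.3(D), $\mathcal T=\eta$. ∎

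The next lemma is due to Livingston [L] and Dunfield–Thurston [DT] for closed surfaces. We repeat their argument in the presence of a boundary.

**2.5. Lemma.** *Let $\Gamma$ be a finite group with $H_1(\Gamma)=H_2(\Gamma)=0$, and let $\tau\in\Gamma$. Let $\Sigma$ have one boundary circle and large genus $h$. Then there are epimorphisms $\pi_1\Sigma\to\Gamma$ sending the boundary to $\tau$, and the mapping class group permutes them transitively.*

*Proof.* They exist because $\Gamma$ is perfect. Two of them glue to a closed surface, which bounds over $B\Gamma$. This gives a cobordism between them, relative to the boundary, with only 1- and 2-handles. Sliding handles as in 2.4, we see that the two become equivalent after trivial handles are added.

Put $n=|\Gamma|$. In a subsurface of genus $n$, choose loops $a_1,\dots,a_n$, one on each handle, such that all the products $a_{i+1}\cdots a_j$ are represented by nonseparating simple curves. Two of the $n+1$ initial products have the same image, so one of these curves lies in the kernel.

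If $h\ge n^2$, we get in this way $n$ disjoint handles, each containing a curve $c_i$ in the kernel. Apply the same argument to the dual curves. It gives a curve in the kernel which meets some $c_j$ once, and hence a trivial handle. Thus adding a trivial handle is surjective on orbits for large $h$, and so eventually bijective. By the first paragraph there is then one orbit. ∎

**2.6. Corollary.** *Let $V$ have holonomy group $G$ on a closed surface $\Sigma$ of large genus. Let $\varphi$ be an orientation preserving automorphism of $(\Sigma,V)$, with mapping torus $M_\varphi$. Then*
$$\nu(\varphi|H^1(\Sigma;V))=\eta^{\langle e(V),[M_\varphi]\rangle}.$$

*Proof.* By 2.5 with $\tau=1$, the bundle extends over a handlebody $W$. The manifold $W\cup_\varphi W$ has $\mathcal T=\nu(\varphi)$ by definition. It has the same class in $H_3(G)$ as $M_\varphi$, because both map with degree one to $M_\varphi\cup_\Sigma W$, whose third homology is $\mathbf Z$. Apply 2.4. ∎

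## §3. Caps

Here we study the failure of (1-3) when a curve in characteristic zero degenerates. Let $\mathcal O$ be the ring of Witt vectors of $k$, and let $E$ be its fraction field. Fix $\Phi\in\mathrm{Gal}(\bar E/E)$ lifting $F$.

**3.1. The defect.** In the situation of 1.4 put
$$d(X,V,t)=\Delta(X,V)\cdot q^{\,r\chi(\mathcal O_X)}\cdot\eta^{\,\mathrm{CS}(V,t)}\in A.$$
It is multiplicative under disjoint unions. For unramified $V$ and $t=t^0$ we write $d(X,V)$.

Now let $V$ be a symplectic sheaf on a curve $Y$ over a field of characteristic zero, and let $\sigma$ be an element of the absolute Galois group. Define $d(Y,V,\sigma)$ by the same formula, with three changes:

- $F$ is replaced by $\sigma$;
- $q$ is replaced by the eigenvalue of $\sigma$ on $\Lambda(-1)$;
- CS is replaced by the value at $\sigma$ of the quadratic character obtained by integrating $e(V)$ over $\bar Y$.

The use of moduli in the next lemma comes from [AV], where it is credited to a suggestion of Sawin.

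**3.2. Lemma.** *Let $Y$ be a geometrically connected curve of large genus $h$ over $E$. If $V$ and $V'$ have geometric monodromy group $G$, then $d(Y,V,\Phi)=d(Y,V',\Phi)$.*

*Proof.* Let $\mathfrak M$ be the stack over $E$ of curves of genus $h$ with such a sheaf. It is a $\mu_2$-gerbe over a finite étale cover of the moduli stack of curves, and it is geometrically connected by 2.5.

The spaces $H^1$ form a locally constant sheaf of quadratic spaces on $\mathfrak M$. The integral of $e$ along the fibres is a character $c$ of $\pi_1\mathfrak M$. Consider the homomorphism
$$\pi_1\mathfrak M\to A,\qquad\gamma\mapsto\nu(\gamma|H^1)\,\eta^{c(\gamma)}.$$
Choose an embedding $\bar E\subset\mathbf C$. By 2.6 this homomorphism is trivial on the geometric fundamental group, so it factors through $\mathrm{Gal}(\bar E/E)$. It therefore has the same restriction to any two $E$-points. The remaining factors of $d$ depend only on the isometry class of $H^1$, on $h$ and on $\Phi$. ∎

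**3.3. Models and caps.** A *model* consists of the following data:

- a flat projective $\mathcal O$-scheme $\mathcal C$ with smooth one-dimensional generic fibre $Y$ and reduced special fibre $C$;
- a finite set $D\subset C$ such that $U=C-D$ is smooth;
- a symplectic sheaf $V$ on $\mathcal C-D$.

Let $X$ be the normalization of $C$, and put $S=X-U$. The *cap* of the model is the completed semilocal ring $R=\hat{\mathcal O}_{\mathcal C,D}$, together with the sheaf $V$ on $\mathrm{Spec}\,R-D$. The total ring of fractions of $R/p$ is $\prod_{v\in S}K_v$. Thus the cap determines the local data $V_v$, which may be wildly ramified.

**3.4. Proposition.** *To each cap one can attach an element $a\in A$ and trivializations $t=(t_v)_{v\in S}$ such that, for every model with this cap,*
$$d(Y,V,\Phi)=a\cdot d(X,V,t).$$

*Proof.* Let $\Psi$ be the functor of nearby cycles [SGA7], with its action of $\Phi$. We have $H^*(\bar C,\Psi V)=H^*(\bar Y,V)$ and $\Psi V|_U=V$. The cohomology sheaves of $\Psi V$ vanish above degree 1.

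The morphism $\mathrm{Spec}\,R\to\mathcal C$ is regular. By Popescu's theorem and smooth base change, the cap therefore determines the restriction of $\Psi V$ to $\mathrm{Spec}\,R/p$. It also determines the groups $H^i_D=H^i_D(\bar C,\Psi V)$ and their cup products. We compare the three factors of $d$.

*The factor $\Delta$.* Put $H=H^1(\bar Y,V)$ and consider the maps
$$H^1_c(\bar U,V)\xrightarrow{\ \alpha\ }H\xrightarrow{\ \beta\ }H^1(\bar U,V).$$
The map $H^2_c(\bar U,\Lambda(1))\to H^2(\bar Y,\Lambda(1))$ preserves traces, since it sends the class of a point to the class of a point. Hence $\beta$ is the transpose of $\alpha$, and $\ker\beta=(\mathrm{im}\,\alpha)^\perp$.

Let $N=\mathrm{im}\,\alpha\cap\ker\beta$. This subspace is totally isotropic, and
$$N^\perp/N=H^1(\bar X,j_*V)\perp H',\qquad H'=\ker\beta/N.\tag{3-1}$$
There is an exact sequence
$$0\to H^0_D\to H^0(\bar Y,V)\to H^0(\bar U,V)\to H^1_D\to\ker\beta\to0.\tag{3-2}$$
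So $H'$ is the quotient of $H^1_D$ by the radical of the form induced from $H$.

This form is the cup product followed by a trace $H^2_D(\bar C,\Psi\Lambda(1))\to\Lambda$, and the trace depends only on the cap. Indeed, since $R^2\Psi=0$, its source is a quotient of the first cohomology of the geometric punctured branches at $D$. On that group the trace is, up to a universal sign, the sum of the residues. Thus $(H',\Phi)$ depends only on the cap.

By (3-2), in the Grothendieck group of $\Phi$-modules,
$$[N]=[H^0(\bar Y,V)]-[H^0(\bar U,V)]+[H^1_D]-[H^0_D]-[H'].$$
Now (1-1) and (3-1) show that the ratio of the two factors $\Delta$ is
$$\Delta(H',\Phi)\cdot\det(-\Phi|H^1_D\oplus H^0_D\oplus H'),$$
which depends only on the cap.

*The Euler characteristic.* The difference $\chi(\mathcal O_X)-\chi(\mathcal O_Y)$ is the codimension of $R/p$ in its normalization.

*The Chern–Simons invariant.* Let $E'$ be the fixed field of $\Phi$. Its absolute Galois group maps isomorphically onto that of $k$. So $\Psi$ descends to $C$, where it computes the cohomology of $Y_{E'}$.

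The group $H^3(D,\Psi\mathbf Z/2)$ vanishes, because $R^i\Psi=0$ for $i>1$ and $k$ has cohomological dimension 1. Choose a trivialization of $e(V)$ in $H^0(D,\Psi J_V)$. This choice involves only the cap. Let $t_v$ be its restrictions to the branches.

The chosen trivialization lifts $e(V)\in H^3(C,\Psi\mathbf Z/2)$ to $H^3_c(U,\mathbf Z/2)$. By naturality, this lift is the relative class defined by $t$. Since $p$ is odd, the map $H^3_c(U,\mathbf Z/2)\to H^3(Y_{E'},\mathbf Z/2)$ preserves traces. Hence the two Chern–Simons factors are equal. ∎

**3.5. Proposition.** *The defect of an unramified symplectic sheaf is trivial:*

*(A) on a curve over a finite field of characteristic other than $2,\ell$;*

*(B) on a curve over a field of characteristic zero.*

*Proof.* (A) First take $V=V^0$. The subspace $H^1(\bar X,\Lambda)^r$ is Lagrangian, and $F$ acts on $H^1(\bar X,\Lambda)$ as a symplectic similitude with multiplier $q$. So (1-1) and (1-2) give $\Delta(X,V^0)=q^{r\chi(\mathcal O_X)}$. As $e(V^0)=0$, we get $d(X,V^0)=1$.

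Let $V$ be arbitrary. For a suitable $n$, every component of $X$ has as many closed points of degree $n$ as we wish at which Frobenius acts trivially on $V$ and on $\Lambda(1)$. This follows from the Weil bound on a trivializing cover. Identify such points in pairs, so as to obtain a geometrically connected stable curve $C$ of large genus.

At each node the two stalks of $V$ may be glued by any symplectic isomorphism. With enough nodes we obtain a sheaf on $C$ with geometric monodromy group $G$. Do the same for $V^0$.

The stack of stable curves is smooth over $\mathbf Z$, and smooth curves are dense in it [DM]. So $C$ lifts to a scheme $\mathcal C$ over $\mathcal O$ with smooth generic fibre. Both sheaves extend to $\mathcal C$. Their geometric monodromy on the generic fibre is still $G$, because specialization of fundamental groups is surjective.

Take $D$ to be the set of nodes. Both sheaves are constant on $\mathrm{Spec}\,R$, so the two models have isomorphic caps, by an isomorphism preserving $t^0$. Now 3.2 and 3.4 give $d(X,V)=d(X,V^0)=1$.

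(B) Spread out the curve and the sheaf over a normal domain of finite type over $\mathbf Z[1/2\ell]$. The defect is a locally constant class function on the fundamental group of its spectrum. It is trivial on Frobenius elements by (A), and hence trivial by Chebotarev's theorem. ∎

## §4. The local constants

We first show that the defect depends only on the local data. We then separate the contributions of the individual places. Symplectic sheaves will be viewed as torsors under the finite étale group scheme $\mathcal G=\mathrm{Aut}(V^0)$.

**4.1. Theorem (Locality).** *Let $V$ and $V'$ be symplectic sheaves on $X-S$ and $X'-S'$. Suppose given a bijection $S\to S'$ and $k$-linear isomorphisms of the corresponding local data. Then $d(X,V,t)=d(X',V',t)$ for every $t$.*

The proof combines Serre's quotient construction [Se] with formal patching as in [HS]. The idea of lifting a wild cover only birationally appears in Garuti [G].

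*Proof.* *Step 1. A model for $X$.* We may treat each component separately, so let $X$ be connected.

Let $P$ be the projective space over $\mathcal O$ of the sum of two copies of the regular representation of $\mathcal G$. Choose an embedding $X\subset\mathbf P^n_k$, and put $Z=(P/\mathcal G)\times\mathbf P^n$. Let $b$ be the relative dimension of $Z$, and let $Z^\circ$ be the open subset coming from the points of $P$ with trivial stabilizer. It is smooth over $\mathcal O$ and carries a symplectic sheaf. Its complement in $Z_E$ has codimension at least 2.

The twist of $P$ by the torsor $V$ is a projective space over $k(X)$. So it has a rational point in the free locus. This gives an embedding of a dense open subset of $X$ in $Z^\circ_k$, along which the sheaf on $Z^\circ$ restricts to $V$.

Embed $Z$ in a projective space. Choose $b-1$ forms of the same degree which generate the ideal of $X$ in $Z_k$ at the generic point of $X$. Their lifts to $\mathcal O$ are Zariski dense among all tuples of forms over $E$. By Bertini's theorem, some lift cuts out on $Z_E$ a smooth curve contained in $Z^\circ$. The zero scheme of this lift is smooth over $\mathcal O$ at the generic point of $X$.

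Normalize the irreducible component through that point. Then contract all the other components of its special fibre, which is possible over a henselian base [BLR, §6.7]. We obtain a normal projective scheme $\mathcal C$. Its special fibre is generically reduced, hence reduced, and has normalization $X$. For a sufficiently large $D$, this is a model whose set of branches $S^+$ contains $S$.

*Step 2. The extra branches.* At a place $v\in S^+-S$ the sheaf $V$ is unramified, and we take $t_v=t^0$. Add to $X'$ a projective line over the residue field of $v$, with one marked point and the geometrically constant sheaf defined by $V_v$. By 3.5(A) this does not change the defect of $X'$. So we may assume that $S=S^+$.

*Step 3. A model for $X'$ with the same cap.* Let $R$ be the ring of the cap of $\mathcal C$. Form a reduced curve $C'$ from $X'$ by replacing $\prod_{v\in S'}\hat{\mathcal O}_v$ by its subring $R/p$.

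For a reduced projective curve, the map from its deformations to those of its completed local rings, at a finite set containing the singular points, is formally smooth [SP]. Ample line bundles lift as well. Hence $C'$ lifts to a flat projective scheme $\mathcal C'$ whose completed ring at $D$ is $R$. Its generic fibre is smooth, since $C'-D$ is smooth and $R[1/p]$ is regular.

Let $B$ be the finite $R$-algebra obtained by normalizing $R$ in the torsor of the cap. Modulo $p^m$, the torsor $V'$ lifts uniquely to the complement of $D$ in $\mathcal C'$. The given isomorphisms on the branches also lift uniquely. So this torsor glues with $B/p^m$ to a coherent algebra with $\mathcal G$-action.

By Grothendieck's existence theorem, these algebras come from a coherent algebra on $\mathcal C'$. It is a torsor near $C'-D$, and its pullback to $\mathrm{Spec}\,R-D$ is the given torsor. Since $\mathcal C'$ is proper, it is a torsor on all of $\mathcal C'-D$. Thus $\mathcal C'$ is a model with the same cap.

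Let $a$ and $t$ be attached to this cap. By 3.4 and 3.5(B),
$$a\cdot d(X,V,t)=1=a\cdot d(X',V',t).$$
Changing one $t_v$ multiplies both defects by $\eta$, so they agree for all $t$. ∎

**4.2. Boundaries.** In this subsection and the next, $\mathcal G$ is any finite étale group scheme over $\mathbf Z_p$ whose geometric fibre $\Gamma$ has $H_1(\Gamma)=H_2(\Gamma)=0$.

Let $\mathcal L$ be the free abelian group on the isomorphism classes of $\mathcal G$-torsors over local fields of characteristic $p$, with the unramified ones set equal to zero. A torsor on a dense open subset of a curve $X$ over $\mathbf F_p$ has a *boundary* $\partial X\in\mathcal L$, the sum of its localizations. Let $\mathcal R\subset\mathcal L$ be the subgroup generated by all boundaries.

Every local torsor occurs at some place of some curve. Indeed, a torsor over $k((u))$ descends to the henselization of $k(u)$, and hence to a finite extension of $k(u)$ inside $k((u))$.

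**4.3. Lemma.** *Every element of $\mathcal L$ has an odd multiple in $\mathcal R$.*

*Proof.* *Step 1.* Let $x$ be a torsor over $K$, and let $K'/K$ be separable of degree $n$. We claim that
$$x|_{K'}\equiv n\,x\pmod{\mathcal R}.\tag{4-1}$$
Realize $x$ at a place $v$ of a connected curve $X$. By weak approximation and Krasner's lemma, there is a cover $X_1\to X$ of degree $n$ which has completion $K'$ over $v$ and splits at the other ramified places. Then $\partial X_1-n\,\partial X=x|_{K'}-nx$.

*Step 2.* By (4-1) we may replace $K$ by extensions of odd degree. Let $k$ be its residue field, and let $\mathcal O$ and $E$ be as in §3.

The number of Sylow 2-subgroups of $\Gamma$ is odd. After an unramified extension of odd degree, one of them is therefore the fibre of a subgroup scheme $\mathcal Q\subset\mathcal G_{\mathcal O}$. The $K$-scheme $x/\mathcal Q$ has odd degree, so after a further extension of odd degree the torsor $x$ reduces to $\mathcal Q$. Its inertia group is then cyclic of 2-power order, generated by some $\tau\in\Gamma$. In particular $x$ is tame. It is thus the localization at $0$ of a torsor $\mathbf x$ on $\mathbf G_m$ over $\mathcal O$.

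*Step 3.* Recall that a tame torsor on a punctured curve specializes to a torsor on the punctured tangent line at each puncture [D2, §15]. The specialization determines the local torsor up to isomorphism.

Let $\mathfrak N$ be the stack over $E$ which classifies the following data:

- a curve $Y$ of large genus $h$, with a point $y$ and a nonzero tangent vector at $y$;
- a $\mathcal G$-torsor $P$ on $Y-y$ with geometric monodromy group $\Gamma$;
- an isomorphism of the specialization of $P$ at $y$ with $\mathbf x$.

It is finite étale over the moduli stack of curves with a tangent vector, and its fibre is the set of epimorphisms of Lemma 2.5. So $\mathfrak N$ is nonempty and geometrically connected.

The quotient $P/\mathcal Q$ is an open subset of a curve $Y'$, of a fixed genus $h'$, and $P$ is a $\mathcal Q$-torsor over it. The punctured tangent lines of $Y'$ at the points over $y$ are identified with $\mathbf x/\mathcal Q$. The specialization of the $\mathcal Q$-torsor is identified with $\mathbf x\to\mathbf x/\mathcal Q$.

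Let $\mathfrak N'$ be the stack over $\mathcal O$ of marked curves of genus $h'$ with a $\mathcal Q$-torsor on the complement of the markings and with these two identifications. We have constructed a morphism $\mathfrak N\to\mathfrak N'_E$. Hence $\mathfrak N'_E$ has a geometrically connected component.

*Step 4.* The order of $\mathcal Q$ is prime to $p$. So the stack of marked curves with such a torsor is fibrewise dense in a smooth proper stack over $\mathcal O$, the stack of twisted covers [ACV]. The two identifications form a torus bundle over a finite étale cover of it. They extend over the boundary, because the marked points of a stable curve are smooth.

It follows that the geometric components of the two fibres of $\mathfrak N'$ correspond bijectively, compatibly with the Galois action. Thus the smooth stack $\mathfrak N'_k$ has a geometrically irreducible component. By the Lang–Weil estimate, applied to its scheme of pluricanonical frames, it has a point over an extension $k'/k$ of odd degree.

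This point is a curve with a $\mathcal Q$-torsor, and so with a $\mathcal G$-torsor. Its boundary is $\sum_i x|_{K_i}$, where the $K_i$ are the residue fields of $(x/\mathcal Q)\otimes_kk'$. The sum of the degrees $[K_i:K]$ is odd. By (4-1), an odd multiple of $x$ lies in $\mathcal R$. ∎

*Proof of Theorem 1.6.* Take $k=\mathbf F_p$ and $\mathcal G=\mathrm{Aut}(V^0)$. Realize a local datum $x$ on a curve $X$, and apply 4.1 with $X'=X$ and an automorphism of $x$. This shows that automorphisms of $x$ fix its trivializations. So we can choose a trivialization $t^*(x)$ for each isomorphism class, with $t^*=t^0$ on unramified data.

By 4.1, the defect $d(X,V,t^*)$ depends only on $\partial X$. It is multiplicative under disjoint unions, and therefore defines a homomorphism $\mathcal R\to A$. The group $A$ has exponent 2. By 4.3, this homomorphism extends uniquely to a homomorphism $\mathcal L\to A$. Write its value on $x$ as $(w(x),\eta^{c(x)})$, and put $t(x)=t^*(x)+c(x)$. Then (1-3) holds.

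Conversely, any assignment satisfying (A) and (B) defines in this way an extension of the same homomorphism. This proves uniqueness. ∎

## §5. Local constants and $\varepsilon$-factors

We now compare the new constants with the classical ones. The sign $w$ turns out to be the root number. The trivialization $t$ retains the square class of the $\varepsilon$-factor of a Lagrangian summand.

**5.1.** Deligne [D1, §§6–7] defines constants $\varepsilon_0(V,\psi,dx)\in\bar\Lambda^\times$ for local representations over $\Lambda$. Put $\varepsilon=\varepsilon_0/\det(-F|V^I)$, where $I$ is the inertia group. For a sheaf on an open subset of a connected curve, his product formula reads
$$\det(-F|R\Gamma(\bar X,j_*V))^{-1}=\prod_v\varepsilon(V_v,\psi_v,dx_v).\tag{5-1}$$
Here $\psi$ is a nontrivial character of the adeles which is trivial on the function field, and $dx$ gives the quotient volume 1. We use two normalizations.

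If $V$ is symplectic, take $dx$ self-dual. The resulting *root number* $\varepsilon(V)$ is independent of $\psi$. It equals $\pm1$ by the local functional equation, and it equals $1$ for unramified $V$.

If $V_1$ has rank $r$ and trivial determinant, take $\psi$ of conductor zero and give the ring of integers volume 1. The resulting number $\varepsilon(V_1)$ is independent of $\psi$, and so lies in $\Lambda^\times$. It equals $1$ for unramified $V_1$. The right side of (5-1) becomes $q^{r(g-1)}\prod_v\varepsilon(V_{1,v})$.

**5.2. Lemma.** *The class $e$ vanishes on the subgroup $\mathrm{SL}_r(\Lambda)\times\Lambda^\times\subset\tilde G$ of matrices $\mathrm{diag}(a,\mu\,{}^ta^{-1})$.*

*Proof.* By the Künneth formula and 1.3, it suffices to consider $\mathrm{SL}_r(\Lambda)$. Adding a trivial line, we may assume that $r$ is even. By 2.4 we must show that $\mathcal T(M,V_1\oplus V_1^\vee)=1$ when $V_1$ has holonomy group $\mathrm{SL}_r(\Lambda)$.

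Put $H_1=H^1(\Sigma;V_1)$. Then $H=H_1\oplus H_1^\vee$ and $L_i=l_i\oplus l_i^\perp$, where $l_i=H^1(W_i;V_1)$. The volume elements of $l_i$ and of $l_i^\perp=(H_1/l_i)^\vee$ determine a volume element of $H_1$. By duality and multiplicativity of torsion, this element is the torsion of $\Sigma$, for both $i=1,2$. So an element of $\mathrm{SL}(H_1)$ carries the based Lagrangian $L_1$ to $L_2$, and (1-1) applies. ∎

Choose a trivialization of $e$ on this subgroup. For every sheaf $V_1$ with trivial determinant it gives a trivialization $t_{V_1}$ of $e(V_1\oplus V_1^\vee(1))$. Over a local field $t_{V_1}$ does not depend on the choice. Indeed, two choices differ by a class in $H^2(\Lambda^\times;\mathbf Z/2)$, and the cyclotomic character is unramified.

**5.3. Theorem.** *(A) For every local datum $x=(K,V)$, the sign $w(x)$ is the root number $\varepsilon(V)$.*

*(B) Let $V=V_1\oplus V_1^\vee(1)$ with $\det V_1=1$. Then $t(x)=t_{V_1}$ if and only if $\varepsilon(V_1)$ is a square in $\Lambda$.*

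*Proof.* (A) Since $H^2$ is dual to $H^0$, the left side of (5-1) is the first component of $\Delta(X,V)$. So $w/\varepsilon$ is a homomorphism $\mathcal L\to\{\pm1\}$ which is trivial on $\mathcal R$. By 4.3 it is trivial.

(B) Let $V_1$ be a sheaf with trivial determinant on an open subset of a connected curve, and put $V=V_1\oplus V_1^\vee(1)$. The subspace $H^1(\bar X,j_*V_1)$ is Lagrangian. By (1-1), duality and (5-1),
$$\Delta(X,V)=\det(-F|R\Gamma(\bar X,j_*V_1))=q^{r(g-1)}\prod_v\varepsilon(V_{1,v})$$
in $A$. The trivialization $t_{V_1}$ is defined globally, so its Chern–Simons invariant is zero.

Compare this with (1-3). The function which sends a local representation $V_1$ to
$$\eta^{\,t(x)-t_{V_1}}\cdot\varepsilon(V_1)\in\Lambda^\times/\Lambda^{\times2}$$
is trivial on unramified representations and on boundaries. By 4.3, applied to the constant group $\mathrm{SL}_r(\Lambda)$, it is trivial. ∎

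**5.4. Remark.** As in Deligne's construction of $\varepsilon$-factors, the existence of $t(x)$ is proved by a global argument. We have not given a closed formula for it beyond 5.3(B). The hypothesis $p\ne2$ is used in 1.4, 3.4 and 4.3. The analogous problem over number fields, also raised in [AV], is not treated here.
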